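\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\LL}{{\cal L}}
\newcommand{\ZZ}{{\cal Z}}
\newcommand{\Ent}{{\rm Ent}}
\newcommand{\Cov}{{\rm Cov}}
\newcommand{\one}{{\bf 1}}

\begin{document}
\title{Facets and Amoebae of Convex Random Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider integer-valued random surfaces on $\Z^2$ with a periodic convex
nearest-neighbor interaction, such as the solid-on-solid, discrete Gaussian
and Lipschitz models. We prove that, at every temperature, the surface
tension is differentiable at each interior slope outside the dual of the
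period lattice. The equilibrium crystal therefore has facets only at lattice
slopes, and its phase diagram is, topologically, an amoeba. We also prove
that correlations in a facet decay exponentially, at a rate bounded below by
the width of the facet. For finite potentials we identify the facet with the
Wulff shape of the step free energy. No exact solution, small parameter or
reflection symmetry is used.
\end{abstract}

\tableofcontents

\section{Introduction}

The equilibrium shape of a crystal is the graph of the Legendre transform of
its surface tension $\sigma$. The shape contains a flat piece of slope $s$,
whether a facet or a straight segment, exactly when $\sigma$ fails to be
differentiable at $s$. To find the facets of a model of a crystal surface is
thus to find the singularities of $\sigma$.

For periodic dimer models this was done by Kenyon, Okounkov and Sheffield
\cite{KOS}. The surface tension is smooth except at lattice points of the
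Newton polygon. Its gradient maps the remaining slopes onto the interior of
an amoeba, less finitely many points at most. The holes of the amoeba are the
facets, and they carry the phases with exponentially decaying correlations.
The proofs depend on the Kasteleyn determinant, and it is natural to ask how
much of this picture belongs to random surfaces in general.

Sheffield \cite{Sh} supplied two parts of the answer for all convex
nearest-neighbor potentials. The surface tension is strictly convex (see also
\cite{LT}), and a phase whose slope is not a lattice point is \emph{rough}:
its heights cannot be localized. Roughness concerns the fluctuations of one
Gibbs measure, however, while a facet concerns the free energies of
neighboring slopes. A link between the two was missing. To our knowledge it
was not known, even for the solid-on-solid model, whether $\sigma$ has
corners at non-lattice slopes. Regularity of $\sigma$ is known for
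real-valued surfaces with uniformly convex potentials \cite{FS,AW}. The finer
results for integer-valued surfaces concern slope zero \cite{La}, or
perturbative regimes \cite{GMT,LL}.

In this paper we show that $\sigma$ is differentiable at every rough slope
(Theorem \ref{main}). It follows that facets occur only at lattice slopes,
and that each convex model has an amoeba, homeomorphic to its set of slopes
with the lattice points removed (Theorem \ref{amoeba}). In higher dimensions,
by contrast, sloped surfaces can be rigid \cite{AGP}.

The result comes from one inequality. Take two copies $h,h'$ of the surface,
independent given a common distant boundary. We show that
$$
\PP(0\hbox{ and }x\hbox{ are joined by a path on which }h>h')\le e^{-w(x^\perp)},
$$
where $w(x^\perp)$ is the width of the facet in the direction perpendicular
to $x$, multiplied by $|x|$. In a rough phase the left side is $1/2$ for
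every $x$, so the facet is a point. In a facet the same inequality gives
exponential decay of correlations (Theorem \ref{decay}).

We also show, for finite potentials, that the free energy of a single step
exists and equals a one-sided derivative of $\sigma$ (Theorem \ref{step}).
The relation between these two quantities was studied by Bricmont, El
Mellouki and Fr\"ohlich \cite{BEF}, who obtained one inequality from
correlation inequalities. Miracle-Sol\'e \cite{MS} proved equality for the
Ising model at low temperature. Our version holds at all temperatures and
slopes, with boundary values sampled from the phase itself.

Comparing two copies of a surface, and exchanging them across a level line,
are ideas from \cite{Sh} and \cite[Section 4]{KOS}. Our addition is to sample
a sparse grid from the phase and to give both copies these same boundary
values. Steps can then be inserted between the grid lines without paying a
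boundary cost, which would be as large as the quantity we want to estimate.
There is an analogous differentiability theorem in Aubry--Mather theory
\cite{Se}, where a foliation by minimizers plays the role of roughness.

Several parts of the dimer picture are not obtained here. We do not prove
that every smooth phase has a facet, that $\sigma$ is twice differentiable,
or that the height variance in a rough phase is logarithmic.

\section{Definitions}

\subsection{Potentials}

Let $\LL\subset\Z^2$ be a sublattice of finite index, and let
$\LL^*=\{s: s\cdot x\in\Z \hbox{ for all }x\in\LL\}$. Fix $m$ with
$m\Z^2\subset\LL$. A \emph{potential} assigns to each oriented edge $yz$ of
$\Z^2$ a convex function $V_{yz}:\Z\to[0,\infty]$ which tends to infinity at
$\pm\infty$. We assume that $V_{yz}(n)=V_{zy}(-n)$ and that $V$ is
$\LL$-invariant. The temperature is absorbed in $V$. For an integer-valued
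function $h$, the \emph{energy} of the edge is $V_{yz}(h(z)-h(y))$, and the
\emph{weight} of a set of edges is the exponential of minus their total
energy.

Every potential in this paper is of one of two types.
\begin{itemize}
\item \emph{Soft}: each $V_{yz}$ is finite, and
$V_{yz}(n\pm1)\le C(1+V_{yz}(n))$. Examples are the solid-on-solid model
$\beta|n|$ and the discrete Gaussian model $\beta n^2$.
\item \emph{Hard}: each $V_{yz}$ is finite only on a bounded set. Examples
are integer Lipschitz functions and periodically weighted domino tilings.
\end{itemize}

For finite $Q\subset\Z^2$, let $\partial Q$ be its outer vertex boundary and
let $H_Q$ be the energy of the edges touching $Q$. Given boundary values
$\varphi$, we write $Z_Q(\varphi)=\sum e^{-H_Q}$ for the partition function
and $P_Q^\varphi$ for the corresponding probability measure. Adding an
integer constant to $\varphi$ does not change $Z_Q(\varphi)$.

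\subsection{Gibbs measures and surface tension}

A \emph{Gibbs measure} is a law of $h:\Z^2\to\Z$ whose conditional law in
each finite $Q$, given the rest, is $P_Q^h$. A \emph{gradient Gibbs measure}
is the same thing for functions modulo constants. It is \emph{smooth} if it
is the image of a Gibbs measure, and \emph{rough} otherwise.

Let $\nu$ be a law of functions modulo constants, invariant under some
sublattice of finite index. It has \emph{slope} $s$ if
$\E[h(x)-h(0)]=s\cdot x$ for $x$ in that sublattice. Its free energy per
vertex is
$$
f(\nu)=\lim_{\Lambda\uparrow\Z^2}|\Lambda|^{-1}
\big(\E[\hbox{energy of the edges in }\Lambda]-\Ent(h|_\Lambda)\big),
$$
where $\Ent$ is Shannon entropy modulo constants. Averaging $\nu$ over
translations in $\LL$ does not change $f$. If $f(\nu)<\infty$ then every edge
has finite expected energy, because the entropy of an increment is at most
$\frac12\E V+\log\sum_n e^{-V(n)/2}$.

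The \emph{surface tension} $\sigma(s)$ is the infimum of $f(\nu)$ over such
measures of slope $s$. Let $U$ be the interior of $\{\sigma<\infty\}$. We use
the following results from Chapters 6, 8 and 9 of \cite{Sh}.

\begin{thm}[\cite{Sh}]\label{Sheff}
The function $\sigma$ is strictly convex on $U$. For each $s\in U$ there is
an $\LL$-invariant, tail-trivial gradient Gibbs measure $\mu_s$ of slope $s$
with $f(\mu_s)=\sigma(s)$. If $\mu_s$ is smooth, then $s\in\LL^*$.
\end{thm}

Write $\partial\sigma(s)$ for the subdifferential and $\sigma'(s;v)$ for the
one-sided directional derivative. Put
$$
w_s(v)=\sigma'(s;v)+\sigma'(s;-v)=\max_{B,B'\in\partial\sigma(s)}(B-B')\cdot v .
$$
Then $\sigma$ is differentiable at $s$ if and only if $w_s=0$.

From now on $s\in U$ is fixed. Expectations of functions of $h$, or of
boundary values $\varphi$, are taken under $\mu_s$ unless we say otherwise.

\subsection{The lattice condition}

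By convexity of $V$, the weight $W$ of any set of edges satisfies
\begin{equation}\label{lattice}
W(a)\,W(b)\le W(a\vee b)\,W(a\wedge b).
\end{equation}
This inequality is preserved when some of the variables are summed out
\cite{AD,KR}. In particular it holds for partition functions, as functions of
their boundary values. It implies that $P_Q^\varphi$ is increasing in
$\varphi$ and satisfies the FKG inequality.

It also implies that the law $p$ of $h(y)$ under $P_Q^\varphi$ is
log-concave. Indeed, for $l<k$, apply \eqref{lattice} to the data
$(\varphi,k+1)$ and $(\varphi+k-l,k)$ on $\partial Q$ and $y$. This gives
$p(k+1)p(l)\le p(k)p(l+1)$.

\section{Surface tension and steps}

\subsection{Cells}\label{cells}

Fix $x=(x_1,x_2)\in\LL$ with $x_2\ge2$, and put $x^\perp=(x_2,-x_1)$. Other
directions are treated by rotating the model through a multiple of $\pi/2$.
Constants may depend on $V$, $s$ and $x$.

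Let $\gamma$ be the lattice path which starts at $0$, takes one step up, runs
horizontally to $(x_1,1)$, and then goes up to $x$. Extend it periodically in
both directions. It meets each row $\{y_2=jx_2\}$ in a single vertex.

Let $\rho$ be a large multiple of $2m$ and let $N\ge1$. The \emph{grid}
consists of the lines $\gamma+j\rho e_1$ and the rows $\{y_2=jNx_2\}$,
$j\in\Z$. It is connected, and it cuts the plane into \emph{cells}. There are
$\rho Nx_2$ vertices in a period. Let $Q=Q(\rho,N)$ be the cell between
$\gamma$ and $\gamma+\rho e_1$ which lies just above row $0$. Its
\emph{middle line} is $\gamma+\frac\rho2e_1$.

Let $\chi$ be the staircase which increases by one on passing to the right of
the middle line of any cell. We normalize it so that on $Q\cup\partial Q$ it
is the indicator of the vertices strictly to the right of the middle line.
Its slope is
$$
\delta=\frac{x^\perp}{\rho x_2}.
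$$

\subsection{The step free energy}

In the rest of this section the potential is soft. The cost of a step in $Q$
is
$$
T^\pm(Q)=\E\log\frac{Z_Q(\varphi)}{Z_Q(\varphi\pm\chi)} .
$$
It is finite, since $-H_Q(h\pm\chi)\le\log Z_Q(h\pm\chi)\le C|Q|$, and the
same holds without $\chi$.

\begin{prop}\label{tiling}
There is a constant $C$, independent of $\rho$ and $N$, such that
$N\sigma'(s;\pm x^\perp)\le T^\pm(Q)+C$.
\end{prop}

\begin{proof}
Sample $\varphi$ on the grid from $\mu_s$ and add $\pm\chi$. Fill the cells
independently according to their Gibbs laws. This defines a periodic measure
$\nu^\pm$ of slope $s\pm\delta$. The same construction without $\chi$
reproduces $\mu_s$.

The entropy of the grid is the same for the two measures. The energy of the
grid changes on one edge per cell, by a bounded amount in expectation. Given
the grid, each cell contributes minus the logarithm of its partition function
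to the free energy. Hence
$$
\sigma(s\pm\delta)\le f(\nu^\pm)\le\sigma(s)+\frac{T^\pm(Q)+C}{\rho Nx_2}.
$$
By convexity, $\sigma(s\pm\delta)-\sigma(s)\ge\sigma'(s;\pm x^\perp)/(\rho x_2)$.
\end{proof}

This bound is asymptotically sharp.

\begin{thm}\label{step}
For a soft potential, let $Q_N=Q(4mN,N)$. The step free energy
$\tau_s(x)=\lim_{N\to\infty}T^+(Q_N)/N$ exists, and
$$
\tau_s(x)=\sigma'(s;x^\perp).
$$
Consequently $\partial\sigma(s)$ is the Wulff shape
$\bigcap_x\{B:B\cdot x^\perp\le\tau_s(x)\}$.
\end{thm}

\begin{proof}
By Proposition \ref{tiling} we only need an upper bound. Fix a large multiple
$a$ of $m$, and let $Q^*=Q(2mN,N)$. For $1\le j\le k=\lfloor2mN/a\rfloor-1$,
let $\chi_j$ be the indicator of the vertices to the right of
$\gamma+jae_1$. Put $g_j=\chi_1+\dots+\chi_j$. On $Q^*$, the function $g_k$
is within a bounded distance of a linear function of slope
$\eta=x^\perp/(ax_2)$. We write $Z=Z_{Q^*}$.

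\emph{Steps repel.} The minimum of $\varphi+g_{j+1}$ and $\varphi+j$ is
$\varphi+g_j$, and their maximum is $\varphi+j+\chi_{j+1}$. So
\eqref{lattice} gives
$Z(\varphi+g_{j+1})Z(\varphi)\le Z(\varphi+g_j)Z(\varphi+\chi_{j+1})$. By
induction,
\begin{equation}\label{repel}
\sum_{j=1}^k\E\log\frac{Z(\varphi)}{Z(\varphi+\chi_j)}
\le\E\log\frac{Z(\varphi)}{Z(\varphi+g_k)} .
\end{equation}

\emph{The cost of all the steps.} Conditioning reduces entropy, so
$\E\log Z(\varphi)\le-|Q^*|\sigma(s)+o(N^2)$. We claim that
\begin{equation}\label{lower}
\E\log Z(\varphi+g_k)\ge-|Q^*|\sigma(s+\eta)-o(N^2).
\end{equation}
Take independent $h\sim\mu_s$ and $h^+\sim\mu_{s+\eta}$, both zero at the
origin, and let $u=h+g_k$. By the $L^1$ ergodic theorem,
$\E|u(y)-h^+(y)|=o(N)$ uniformly on $Q^*$. Let $c(y)$ be the graph distance
from $y$ to the complement of $Q^*$. Let $v$ be the median of $u-c$, $h^+$
and $u+c$. Then $v=u$ on $\partial Q^*$, and the set $S=\{v\ne h^+\}$ has
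expected size $o(N^2)$.

Across any edge, the increment of $v$ lies between the smallest and the
largest increment of these three functions. Its energy is therefore at most
$V(\nabla h^+)+C(1+V(\nabla h))$. By uniform integrability,
$\E H_{Q^*}(v)\le\E H_{Q^*}(h^+)+o(N^2)$.

We can recover $h^+$ modulo constants from $v$, the set $S$, and the
increments of $h^+$ on the edges touching $S$. The last two have entropy
$o(N^2)$. Hence $\Ent(v\mid h)\ge\Ent(h^+|_{Q^*})-o(N^2)$. Now \eqref{lower}
follows from the Gibbs variational inequality
$\E\log Z(u)\ge\Ent(v\mid h)-\E H_{Q^*}(v)$.

Since $|Q^*|/k=Nax_2+O(1)$, some term on the left of \eqref{repel} is at most
$$
Nax_2\big(\sigma(s+\eta)-\sigma(s)\big)+o(N).
$$

\emph{Enlarging the cell.} Translate $Q^*$ so that the step in this term
becomes the middle line of $Q_N$. The translation belongs to $\LL$, and now
$Q^*\subset Q_N$. Every edge which touches $Q_N$ and across which $\chi$
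changes also touches $Q^*$. So
$$
\frac{Z_{Q_N}(\varphi+\chi)}{Z_{Q_N}(\varphi)}
=\int\frac{Z_{Q^*}(h+\chi)}{Z_{Q^*}(h)}\,P^\varphi_{Q_N}(dh).
$$
By Jensen's inequality, $T^+(Q_N)$ is at most the chosen term. Let
$N\to\infty$ and then $a\to\infty$.
\end{proof}

\section{Phases}

\subsection{Rough and smooth phases}

If $\mu_s$ is smooth, it is the image of a tail-trivial Gibbs measure
$\tilde\mu_s$. To see this, decompose any Gibbs measure over $\mu_s$ into
tail-trivial ones. Since $\mu_s$ is tail-trivial, almost every component has
image $\mu_s$. For two functions $h,h'$, we write $y\leftrightarrow z$ if $y$
and $z$ are joined by a nearest-neighbor path on which $h>h'$.

Here is the main result.

\begin{thm}\label{main}
Let the potential be soft or hard, and let $s\in U$.
\begin{itemize}
\item[(i)] If $\mu_s$ is rough, then $\sigma$ is differentiable at $s$.
\item[(ii)] If $\mu_s$ is smooth, then for all $y\in\Z^2$ and $x\in\LL$,
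$$
\tilde\mu_s\otimes\tilde\mu_s\,(y\leftrightarrow y+x)\le e^{-w_s(x^\perp)} .
$$
\end{itemize}
\end{thm}

The proof occupies the rest of this section.

\subsection{Two copies with a common boundary}

Let $\PP_Q^\varphi$ be the law of two independent samples $h,h'$ from
$P_Q^\varphi$, and put $D=h-h'$. The FKG inequality for the pair $(h,-h')$
shows that events which are increasing in $D$ are positively correlated.

Let $q_Q(y)=\PP_Q^\varphi(D(y)=0)$. It is the sum of the squares of the
probabilities of the values of $h(y)$, and hence a convex function of the law
of $h(y)$. Therefore
\begin{equation}\label{mono}
q_Q(y)\le\E\big[q_{Q'}(y)\,\big|\,h|_{Q^c}\big],\qquad y\in Q'\subset Q .
\end{equation}
We write $B_t(y)$ for the square of radius $t$ around $y$, and $B_t=B_t(0)$.

\begin{lem}\label{limit}
Let $K$ be a finite set. The following hold in $\mu_s$-probability as
$t\to\infty$, uniformly over finite $Q\supset B_t$.
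\begin{itemize}
\item[(a)] If $\mu_s$ is rough, then $\PP_Q^\varphi(D\ge1\hbox{ on }K)\to1/2$.
\item[(b)] If $\mu_s$ is smooth, then the law of $D|_K$ converges in total
variation to its law under $\tilde\mu_s\otimes\tilde\mu_s$.
\end{itemize}
\end{lem}

\begin{proof}
For (b), sample the boundary from $\tilde\mu_s$. The backward martingale
theorem gives the claim for $Q=B_t$. Passing to a larger $Q$ only decreases
the expected total variation distance.

For (a), fix $y\in K$. By \eqref{mono}, $q_{B_t}(y)$ is a backward
submartingale. It converges to a tail variable, which is a constant $q$.

Suppose that $q>0$. Choose $\varphi$ for which $q_{B_t}(y)\to q$ and for
which the law of the increments under $P^\varphi_{B_t}$ converges to $\mu_s$.
Almost every $\varphi$ will do. For large $t$ the law of $h(y)$ has an atom
of size at least $q/2$. Being log-concave, these laws are tight once they are
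centered at their modes. A subsequential limit of the centered measures is a
Gibbs measure with image $\mu_s$, contradicting roughness.

Thus $q=0$, and by \eqref{mono} $\E q_Q(y)\to0$ uniformly in $Q$. The
variable $D(y)$ is symmetric, and by Cauchy--Schwarz each of its atoms is at
most $q_Q(y)$. So for every $M$,
$$
\tfrac12\ge\PP_Q^\varphi(D\ge1\hbox{ on }K)
\ge\tfrac12-(2M+1)q_Q(y)-\PP_Q^\varphi({\rm osc}_KD>M).
$$
The expectation of the last term is at most $2\mu_s({\rm osc}_Kh>M/2)$. Let
$t\to\infty$ and then $M\to\infty$.
\end{proof}

\subsection{Exchanging boundary values}

The next lemma holds on any finite graph with convex edge potentials.
Suppose that the vertex set is $Q\sqcup\partial_0\sqcup\partial_1$ and that
every edge touches $Q$. Say that a pair $(h,h')$ \emph{separates} if no path
in $Q$ on which $D\le0$ joins a neighbor of $\partial_0$ to a neighbor of
$\partial_1$.

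\begin{lem}\label{swap}
Let $\varphi$ be boundary values on $\partial_0\cup\partial_1$. The total
weight of the separating pairs with common boundary values $\varphi$ is at
most
$$
Z(\varphi+\one_{\partial_1})\,Z(\varphi-\one_{\partial_1}).
$$
\end{lem}

\begin{proof}
Put $g=h'+1$. It has boundary values $\varphi+1$, and $\{D\le0\}=\{h<g\}$.
Let $C$ be the set of vertices of $Q$ joined to a neighbor of $\partial_0$
by a path in $Q$ on which $h<g$. Let $A$ be the set of vertices of
$Q\setminus C$ adjacent to $C\cup\partial_0$, and let
$R=Q\setminus(C\cup A)$. Then $h\ge g$ on $A$. For a separating pair, no edge
joins $C\cup\partial_0$ to $R\cup\partial_1$.

The sets $C$ and $A$ are determined by the values of $h$ and $g$ on
$C\cup A$. Fix the sets and these values. Let $W(a,\psi)$ be the weight of
the edges touching $R\cup\partial_1$, summed over the heights in $R$, when
the heights are $a$ on $A$ and $\psi$ on $\partial_1$. By \eqref{lattice},
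$$
W(h|_A,\varphi)\,W(g|_A,\varphi+1)\le W(h|_A,\varphi+1)\,W(g|_A,\varphi).
$$

Multiply by the weights of the other edges, and sum over the data we fixed.
The left side becomes the total weight of the separating pairs. The right
side becomes a sum over pairs of functions with boundary values
$\varphi+\one_{\partial_1}$ and $\varphi+\one_{\partial_0}$. Each such pair
occurs at most once, because it determines $C$ and $A$ by the same rule.
Finally, $Z(\varphi+\one_{\partial_0})=Z(\varphi-\one_{\partial_1})$.
\end{proof}

\subsection{The basic inequality}

We return to the setting of Section \ref{cells}. Let $\gamma_0$ be the part
of $\gamma$ from $0$ to $x$, and fix a finite set $K\supset\gamma_0$. Let $E$
be the event that $0\leftrightarrow x$ by a path in $K$. Put
$$
p=\tfrac12\ \hbox{ if $\mu_s$ is rough},\qquad
p=\tilde\mu_s\otimes\tilde\mu_s(E)\ \hbox{ if $\mu_s$ is smooth}.
$$

\begin{prop}\label{basic}
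We have $w_s(x^\perp)\le-\log p$.
\end{prop}

This implies Theorem \ref{main}. In the rough case, replace $x$ by $nx$. We
get $n\,w_s(x^\perp)\le\log2$ for all $n$, so $w_s$ vanishes in every lattice
direction. In the smooth case let $K\uparrow\Z^2$. The base point can be
moved to $y$ by translating the potential. The restriction $x_2\ge2$ is
harmless, since $\PP(y\leftrightarrow y+2x)\ge\PP(y\leftrightarrow y+x)^2$.
Here we use that the law of $D$ is $\LL$-invariant and positively correlated,
by Lemma \ref{limit}(b).

To prove the proposition we may assume $p>0$. We place copies of $E$ along
the middle line of $Q$. For $\rho\le j<N-\rho$, let $E_j$ be the translate of
$E$ by $\frac\rho2e_1+jx$, and put
$$
\zeta_j=-\log\PP_Q^\varphi(E_j),\qquad
\xi_Q(y)=-\log\PP_Q^\varphi(D(y)\ge1)=-\log\frac{1-q_Q(y)}2 .
$$
The event $E_j$ depends on vertices at distance at least $c\rho$ from
$\partial Q$. Also $E$ is implied by $\{D\ge1\hbox{ on }K\}$ and implies
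$\{D(0)\ge1\}$. So Lemma \ref{limit} gives
\begin{equation}\label{conv}
\zeta_j\to-\log p\quad\hbox{in probability as }\rho\to\infty,
\hbox{ uniformly in $j$ and $N$.}
\end{equation}
By the FKG inequality,
\begin{equation}\label{dom}
0\le\zeta_j\le\sum_{y\in\gamma_0}\xi_Q\big(y+\tfrac\rho2e_1+jx\big).
\end{equation}
We now treat the two types of potential in turn.

\subsection{Soft potentials}

\begin{lem}\label{ui}
For a soft potential, the variables $\xi_Q(y)$, with $Q$ finite and $y\in Q$,
are uniformly integrable.
\end{lem}

\begin{proof}
By \eqref{mono} and Jensen's inequality, $\xi_Q(y)$ is bounded by a
conditional expectation of $\xi_{\{y\}}(y)$. It suffices to show that the
latter is integrable.

Let $k$ be the most likely value of $h(y)$ given its neighbors. Let
$\Delta\ge0$ be the increase in energy from $k$ to $k+1$. The conditional
probability of $k$ is at most $1/(1+e^{-\Delta})$, so
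$1-q_{\{y\}}(y)\ge\frac12e^{-\Delta}$. Since $k$ minimizes the energy,
softness gives $\Delta\le C(1+H_{\{y\}}(h))$, which is integrable.
\end{proof}

\begin{proof}[Proof of Proposition \ref{basic} for soft potentials]
Split $\partial Q$ into $\partial_0$ and $\partial_1$ according to the value
of $\chi$. Suppose that all the $E_j$ occur. Suppose also that $D\ge1$ on the
$O(\rho)$ vertices of the middle line in $Q$ which lie below the first of the
translates of $\gamma_0$ or above the last. Then there is a path in $Q$ with
$D\ge1$ which joins the two ends of the middle line. By planarity, the pair
separates.

Lemma \ref{swap} and the FKG inequality now give
$$
T^+(Q)+T^-(Q)\le\sum_j\E\zeta_j+O(\rho),
$$
where we used Lemma \ref{ui} for the vertices at the two ends. By
\eqref{conv}, \eqref{dom} and Lemma \ref{ui}, we have
$\E\zeta_j\le-\log p+\varepsilon(\rho)$ with $\varepsilon(\rho)\to0$. So
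Proposition \ref{tiling} yields
$$
Nw_s(x^\perp)\le N\big(-\log p+\varepsilon(\rho)\big)+O(\rho).
$$
Let $N\to\infty$ and then $\rho\to\infty$.
\end{proof}

\subsection{Hard potentials}

For a hard potential, a cell may have no room for a step. This has positive
probability for every $\rho$, so we cannot tile the whole plane as before. We
work in a finite region instead, and keep track of the errors.

\subsubsection{Room for a step}

Let $d(y,z)$ be the minimum, over paths from $y$ to $z$, of the sum of the
largest allowed increments. A partially defined function extends to one with
finite energy on every edge if and only if $h(z)-h(y)\le d(y,z)$ throughout
its domain. One extension is $z\mapsto\min_y(h(y)+d(y,z))$.

For $s'$ in a compact subset of $U$, there is $\kappa>0$ such that
\begin{equation}\label{slack}
d(y,z)\ge s'\cdot(z-y)+\kappa|z-y|-C .
\end{equation}
Indeed, $d$ dominates the expected increments under measures of all slopes
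near $s'$.

We also have the concentration bound
\begin{equation}\label{azuma}
\mu_s\big(|h(z)-h(y)-s\cdot(z-y)|>u\big)\le Ce^{-cu^2/|z-y|}.
\end{equation}
This is the martingale argument of \cite{CEP}. Condition on the increments
outside a large box and normalize $h(y)=0$. The outside then moves as a rigid
block, and \eqref{lattice} still holds. Reveal the heights along a shortest
path from $y$ to $z$. By monotonicity and shift invariance, raising the last
revealed height by $n$ raises the conditional mean of $h(z)$ by an amount
between $0$ and $n$. So Azuma's inequality applies. As the box grows, the
conditional mean tends to $s\cdot(z-y)+O(1)$, by tail triviality.

\begin{lem}\label{tail}
If $t\ge1$ and $Q\supset B_t(y)$, then $\mu_s(\xi_Q(y)>Ct^2)\le Ce^{-ct}$.
\end{lem}

\begin{proof}
Let $G$ be the event that $h(y)<h(z)+d(z,y)$ for all $z\in\partial B_t(y)$.
By \eqref{slack} and \eqref{azuma}, $\mu_s(G^c)\le Ce^{-ct}$.

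On $G$, the maximal extension of $h|_{\partial B_t(y)}$ differs from $h$ at
$y$. Every allowed configuration in $B_t(y)$ has conditional probability at
least $e^{-Ct^2}$. Hence $1-q_{B_t(y)}(y)\ge e^{-Ct^2}$ on $G$. By
\eqref{mono},
$$
1-q_Q(y)\ge e^{-Ct^2}\mu_s\big(G\,\big|\,h|_{Q^c}\big).
$$
The last factor is at least $1/2$ except with probability $2\mu_s(G^c)$.
\end{proof}

\subsubsection{Gluing}

Set $N=\rho^4$. Let $\Lambda$ consist of the cells $Q+i\rho e_1$,
$0\le i<N/\rho$, together with the part of the grid which bounds them. Let
$\Lambda'$ be the part of $\Lambda$ in the rows
$\rho x_2\le y_2\le(N-\rho)x_2$. Fix a large constant $C_0$. Let $\ZZ(s')$ be
the total weight, for the edges inside $\Lambda'$, of the functions on
$\Lambda'$ with $|h(y)-s'\cdot y|\le C_0N^{2/3}$.

\begin{lem}\label{glue}
Uniformly for $s'$ in a compact subset of $U$,
$$
\log\ZZ(s')\le-N^2x_2\,\sigma(s')+O(N^{5/3}).
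$$
\end{lem}

\begin{proof}
Let $v$ run over the lattice generated by $Ne_1$ and $Nx$. On each
$\Lambda'+v$, place an independent sample from the measure defining
$\ZZ(s')$. Raise it by $\lfloor s'\cdot v+\theta\rfloor$, where $\theta$ is a
single uniform variable in $[0,1]$. Keep the values only at distance more
than $C_1N^{2/3}$ from the complement of $\Lambda'+v$.

For $C_1$ large, the resulting partial function satisfies
$h(z)-h(y)\le d(y,z)$. For a path which stays in one translate of $\Lambda'$,
this holds edge by edge. Any other path visits a vertex $u$ at distance at
least $C_1N^{2/3}$ from $y$, and then we apply \eqref{slack} to
$d(y,u)+d(u,z)$.

Take the maximal extension. We obtain a periodic measure of slope $s'$.
Discarding the corridors and refilling them costs $O(N^{5/3})$ in entropy and
energy per period. So its free energy per period is at most
$-\log\ZZ(s')+O(N^{5/3})$. It is also at least $N^2x_2\,\sigma(s')$.
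\end{proof}

\begin{proof}[Proof of Proposition \ref{basic} for hard potentials]
Let $\varphi$ be the restriction of $h\sim\mu_s$ to the grid in $\Lambda$,
with $\varphi(0)=0$. Define the variables $\zeta_j$ in every cell of
$\Lambda$, and let $\zeta$ be the sum of all of them.

Let $G$ be the event, determined by $\varphi$, that the following two
conditions hold. First, $|\varphi(y)-s\cdot y|\le N^{2/3}$ on the grid.
Second, each variable $\xi$ on the right of \eqref{dom}, in each cell, is at
most $Ct^2$, with $C$ as in Lemma \ref{tail} and $t=\lfloor c\rho\rfloor$.

By \eqref{azuma} and Lemma \ref{tail}, $\mu_s(G^c)$ is smaller than any power
of $N$. By the same lemma, the variables $\zeta_j\one_G$ are uniformly
integrable. So \eqref{conv} gives
\begin{equation}\label{zeta}
\E[\zeta\mid G]\le\frac{N^2}\rho\big(-\log p+o(1)\big).
\end{equation}

Let $Q'=Q\cap\Lambda'$. We give it free top and bottom, and take its two
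sides as $\partial_0$ and $\partial_1$. If all the $E_j$ occur, a path with
$D\ge1$ crosses $Q'$ from bottom to top, so the pair separates in $Q'$. A
function on $Q'$ has at most $e^{C\rho^2}$ allowed extensions to $Q$, and
dropping edges only increases weights. Thus Lemma \ref{swap} and the FKG
inequality give
$$
Z_{Q'}(\varphi+\chi)\,Z_{Q'}(\varphi-\chi)\ge
e^{-C\rho^2}Z_Q(\varphi)^2\exp\Big(-\sum_j\zeta_j\Big).
$$
The same holds in every cell.

Let $W(\varphi)$ be the weight of the grid edges multiplied by the partition
functions of all the cells. For $\varphi\in G$, an allowed function on
$\Lambda'$ which equals $\varphi\pm\chi$ on the grid is within
$N^{2/3}+O(\rho)$ of the linear function of slope $s\pm\delta$. It is
therefore counted in $\ZZ(s\pm\delta)$.

Multiply the last inequality over the cells, sum over $\varphi\in G$, and
apply Cauchy--Schwarz. The part of $\varphi$ outside $\Lambda'$ has at most
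$e^{CN\rho}$ values. We get
\begin{equation}\label{cs}
\sqrt{\ZZ(s+\delta)\ZZ(s-\delta)}\ge e^{-CN\rho}\sum_{\varphi\in G}W(\varphi)e^{-\zeta/2}.
\end{equation}

By Jensen's inequality, the logarithm of the sum is at least
$$
\E[\log W\mid G]+\Ent(\varphi\mid G)-\tfrac12\E[\zeta\mid G].
$$
Removing the conditioning from the first two terms changes them by $o(1)$. By
the Markov property they then add up to $\Ent(h|_\Lambda)$ minus the expected
energy in $\Lambda$. By subadditivity of entropy, this is at least
$-N^2x_2\,\sigma(s)-O(N)$.

Combining this with \eqref{zeta}, \eqref{cs} and Lemma \ref{glue}, we find
$$
N^2x_2\big(\sigma(s+\delta)+\sigma(s-\delta)-2\sigma(s)\big)
\le\frac{N^2}\rho\big(-\log p+o(1)\big)+O(N^{5/3}).
$$
By convexity, the left side is at least $N^2w_s(x^\perp)/\rho$. Since
$\rho=N^{1/4}$, the error $N^{5/3}$ is $o(N^2/\rho)$. Let $\rho\to\infty$.
\end{proof}

\section{Random surfaces and crystal facets}

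\subsection{The amoeba of a convex model}

Let $F(B)=\sup_s(B\cdot s-\sigma(s))$ be the free energy in a magnetic field
$B$. For dimers this is the Ronkin function of the spectral curve
\cite{KOS}. In general its graph is the equilibrium crystal, and the part of
the graph with slope $s$ lies over $\partial\sigma(s)$.

\begin{thm}\label{amoeba}
For every soft or hard potential, $\sigma$ is continuously differentiable on
$U\setminus\LL^*$. Its gradient is a homeomorphism from $U\setminus\LL^*$
onto an open set $\A\subset\R^2$. The function $F$ is differentiable on $\A$
and strictly convex on each convex subset of $\A$. Every facet or straight
segment of the crystal with slope in $U$ lies over one of the compact convex
sets $\partial\sigma(n)$, $n\in U\cap\LL^*$.
\end{thm}

\begin{proof}
By Theorem \ref{Sheff}, $\mu_s$ is rough for $s\notin\LL^*$. By Theorem
\ref{main}, $\sigma$ is differentiable there. A convex function which is
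differentiable on an open set is continuously differentiable on it. Strict
convexity makes $\nabla\sigma$ injective, and invariance of domain makes it
an open map.

For $B=\nabla\sigma(s)\in\A$, strict convexity shows that $s$ is the only
subgradient of $F$ at $B$. If $F$ is affine on a segment, with subgradient
$s\in U$, then the segment lies in $\partial\sigma(s)$. This forces
$s\in\LL^*$.
\end{proof}

For dimers, $\A$ is the interior of the amoeba with the images of the nodes
removed. For the solid-on-solid and discrete Gaussian models, where
$\LL=\Z^2$, the theorem says that no facet of non-integer slope appears at
any positive temperature. It also says that each non-integer slope is in
equilibrium with exactly one magnetic field.

\subsection{Correlations in a facet}

The holes of a dimer amoeba carry the gaseous phases. The same is true for
every convex model.

\begin{thm}\label{decay}
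Suppose that $s\in U$ and that $\partial\sigma(s)$ contains a disk of radius
$R>0$. Then $\mu_s$ is smooth. Moreover, there is a constant $C$ such that,
for bounded functions $f,g$ of the heights in finite sets $Y,Y'$,
$$
|\Cov_{\tilde\mu_s}(f,g)|\le C\|f\|_\infty\|g\|_\infty
\sum_{y\in Y,\ z\in Y'}e^{-2R|y-z|}.
$$
\end{thm}

\begin{proof}
Smoothness follows from Theorem \ref{main}(i). Write $\PP$ for
$\tilde\mu_s\otimes\tilde\mu_s$. Since $w_s(x^\perp)\ge2R|x|$, part (ii)
bounds $\PP(y\leftrightarrow z)$ by $e^{-2R|y-z|}$ when $z-y\in\LL$.

By Lemma \ref{ui} or Lemma \ref{tail}, together with Lemma \ref{limit}(b),
each event $\{D(z)\ge1\}$ has positive probability. So the FKG inequality
allows us to extend a path by a bounded number of steps at a bounded cost.
Hence $\PP(y\leftrightarrow z)\le Ce^{-2R|y-z|}$ for all $y$ and $z$. In
particular, all clusters of $\{D\ge1\}$ and of $\{D\le-1\}$ are finite.

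The rest is cluster swapping \cite{Sh}. Fix $h+h'$ and $|D|$. The total
energy of an edge in the two copies is an even convex function of the
increment of $D$. So the signs of $D$ form a ferromagnetic Ising model. In
its Edwards--Sokal representation, $D$ has constant sign on each cluster, and
the clusters are therefore finite. Exchanging $h$ and $h'$ on the clusters
which meet $Y$ preserves the joint law.

Now $\Cov(f,g)=\frac12\E[(f(h)-f(h'))(g(h)-g(h'))]$. If no cluster meets both
$Y$ and $Y'$, the exchange reverses the sign of the first factor and
preserves the second. That event contributes nothing. Its complement has
probability at most $2\sum_{y,z}\PP(y\leftrightarrow z)$.
\end{proof}

\end{document}
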